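\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\rl}{\bm{\lambda}}
\newcommand{\Ent}{\mathbb H}
\newcommand{\SUB}{\mathsf{Sub}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\fcov}{fcov}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\entw}{entw}
\DeclareMathOperator{\Pa}{Pa}
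\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\view}{view}

\title{Tree Decompositions Are Optimal for Monotone Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard algorithms for finding a fixed pattern in a graph, or for evaluating a conjunctive query in a database, run dynamic programming over tree decompositions. We prove that monotone Boolean circuits cannot do better. For every fixed hypergraph $H$ and \emph{every} database, the monotone circuit complexity of the query $H$ equals the size of the smallest such dynamic program, up to a polylogarithmic factor. It follows that the worst-case complexity on databases with $N$ tuples is $N^{\entw(H)\pm o(1)}$, where $\entw$ is the entropic width. Fan, Koutris and Zhao proved this for tropical circuits, and we settle the Boolean case. We also find the exact exponents of the coloured $H$-subgraph problem: $\tw(H)+1$ for monotone circuits, and the tree-depth $\td(H)$ for monotone formulas. The latter improves the exponent $\widetilde\Omega(\td(H)^{1/3})$ of Kush and Rossman. The proofs apply the approximation method with robust sunflowers to negative inputs built from locally consistent constraint systems.
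\end{abstract}

\tableofcontents

\section{Introduction}

Fix a hypergraph $H=(V,E)$ with $k$ vertices. A \emph{database} $D$ for $H$ consists of a finite domain and, for each edge $e$, a set $R_e$ of \emph{tuples}, which are maps from $e$ to the domain. An \emph{answer} is a map $z$ from $V$ to the domain whose restriction $z_e$ lies in $R_e$ for every edge $e$. Deciding whether there is an answer is the problem of evaluating a Boolean conjunctive query without self-joins. With one variable for each tuple, it becomes the monotone function
\[
  f_D(x):=\bigvee_{\text{answers } z}\ \bigwedge_{e\in E}x_{e,z_e},
\]
which says whether the selected tuples contain an answer. When $H$ is a graph, the domain is $[n]$ and all tuples are allowed, $f_D$ is the coloured subgraph isomorphism function $\SUB_{H,n}$.

Dynamic programming computes $\SUB_{H,n}$ with circuits of size $O(n^{\tw(H)+1})$ and formulas of size $O(n^{\td(H)})$, where $\tw$ is treewidth and $\td$ is tree-depth. On sparse databases it helps to treat different answers with different tree decompositions. This idea goes back to the cycle algorithms of Alon, Yuster and Zwick~\cite{AYZ}. It led to the submodular width of Marx~\cite{Marx13} and to the entropic width of Abo Khamis, Ngo and Suciu~\cite{KNS}.

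Whether tree decompositions can be beaten is a long-standing question. Marx~\cite{Marx10} ruled out running time $n^{o(\tw/\log\tw)}$ under the Exponential Time Hypothesis, and conjectured that the logarithm can be removed. Li, Razborov and Rossman~\cite{LRR} proved an $n^{\Omega(\tw/\log \tw)}$ lower bound for bounded-depth circuits. Kush and Rossman~\cite{KR} conjectured that formulas need size $n^{\Omega(\td)}$, and proved $n^{\widetilde\Omega(\td^{1/3})}$ for monotone formulas. Exact exponents are known in algebraic models. Komarath, Pandey and Rahul~\cite{KPR} found them for monotone arithmetic circuits and formulas on complete databases. Fan, Koutris and Zhao~\cite{FKZ} showed that entropic width is the worst-case exponent for tropical circuits.

These algebraic proofs depend on the circuit producing exactly the right monomials. They fail in the Boolean case, where $x\wedge x=x$ and $x\vee(x\wedge y)=x$. For monotone Boolean circuits the exponent is known for cliques~\cite{Raz85,AB}, but to our knowledge the case of a general query has remained open.

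We settle it for each database separately. A \emph{cover} of $D$ is a set $\cP$ of partial assignments with the following property: for every answer $z$, some tree decomposition of $H$ has $z_S\in\cP$ for all of its bags $S$. Let $\cov(D)$ be the least size of a cover. It is the number of table entries in the best dynamic program for $D$. We write $\size(f)$ for the monotone circuit size of $f$.

\begin{theorem}\label{thm:main}
For every fixed $H$ and every database $D$ with at least one answer,
\[
  \Omega\!\left(\frac{\cov(D)}{\log^{2k}(2\cov(D))}\right)\le \size(f_D)\le O(\cov(D)).
\]
\end{theorem}

The theorem is proved in Section~\ref{sec:circuits}. It reduces monotone circuit lower bounds for queries to counting, and we carry out the counting in Section~\ref{sec:widths}. The \emph{entropic width} of $H$ is
\[
  \entw(H):=\sup_{\bm Z}\ \min_{\tau}\ \max_{S\text{ a bag of }\tau}\ \frac{\Ent(\bm Z_S)}{\max_{e\in E}\Ent(\bm Z_e)} .
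\]
Here $\Ent$ is Shannon entropy, $\tau$ ranges over the tree decompositions of $H$, and $\bm Z=(\bm Z_v)_{v\in V}$ ranges over the non-constant random vectors of finite support.

\begin{theorem}\label{thm:entw}
For every fixed $H$, the maximum of $\size(f_D)$ over databases with at most $N$ tuples is $N^{\entw(H)\pm o(1)}$.
\end{theorem}

Section~\ref{sec:formulas} proves an analogue of Theorem~\ref{thm:main} for formulas. On complete databases, the two results give the monotone cases of the treewidth and tree-depth conjectures, with the best possible constants.

\begin{theorem}\label{thm:sub}
For every fixed graph $H$ without isolated vertices, $\SUB_{H,n}$ requires
\begin{enumerate}
\item[(a)] monotone circuits of size $\Omega(n^{\tw(H)+1}/\log^{2k}n)$, and
\item[(b)] monotone formulas of size $n^{\td(H)}/2^{O(\sqrt{\log n})}$.
\end{enumerate}
\end{theorem}

The circuit exponent remains $(1-o(1))(\tw(H)+1)$ for bounded-degree patterns with $n^{o(1)}$ vertices and treewidth at least two (Theorem~\ref{thm:large}).

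\subsection{Sunflowers and local consistency}

We use Razborov's approximation method~\cite{Raz85} in the form developed by Cavalar, Kumar and Rossman~\cite{CKR}. Each gate is approximated by a small family of terms. When a family becomes too large, one finds in it a sunflower adapted to the negative test distribution and replaces the sunflower by its core. Terms that are too wide are trimmed.

The sunflowers in question were introduced by Rossman~\cite{Ros14}. A family $\cF$ of at least two sets, with core $Y=\bigcap\cF$, is a \emph{$(p,\eps)$-robust sunflower} if a $p$-random subset $\bm W$ of the ground set satisfies $\Pr[\exists F\in\cF: F\subseteq \bm W\cup Y]>1-\eps$. The following bound is due to Alweiss, Lovett, Wu and Zhang~\cite{ALWZ}, with refinements in~\cite{Rao,BCW}. A proof of this form is in~\cite[Appendix~A]{CKR}.

\begin{theorem}[Robust sunflower lemma]\label{thm:sunflower}
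There is a constant $c_0\ge2$ such that, for all $p,\eps\in(0,1/2]$ and $\ell\ge1$, every family of at least $(c_0\log(\ell/\eps)/p)^\ell$ sets of size $\ell$ contains a $(p,\eps)$-robust sunflower.
\end{theorem}

We make two changes to the method. First, we do not estimate how many positive inputs are lost by trimming. We keep the trimmed terms and use them as the table entries of a dynamic program. Second, we run the method many times, once for each family of vertex sets that does not contain the bags of a tree decomposition. The negative inputs of each run come from a constraint system that is consistent on every set of that family, but has no solution.

Constraint systems of this kind were obtained for treewidth by Atserias, Bulatov and Dalmau~\cite{ABD}, and the general link between local consistency and tree decompositions is studied by Greco and Scarcello~\cite{GS}. Our construction truncates an infinite tree-like structure. That idea comes from the finite covers of Rosati~\cite{Rosati} and B\'ar\'any, Gottlob and Otto~\cite{BGO}, and from the restricted dualities of Ne\v set\v ril and Ossona de Mendez~\cite{NO}. We give a direct proof of what we need.

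Attaching hidden labels to the values of a variable is also the idea behind lifting with the index gadget~\cite{RM,GGKS}, which has been sharpened using sunflowers~\cite{LMMPZ,dRV}. We expect that lifting Tseitin formulas would give the exponents in Theorem~\ref{thm:sub}, at least up to constant factors. Those lifting theorems work on a product of domains, whereas Theorems~\ref{thm:main} and~\ref{thm:entw} concern arbitrary sets of tuples.

\subsection{Preliminaries}

The edges of $H$ are nonempty and their union is $V$. A \emph{tree decomposition} is a tree with a \emph{bag} $S\subseteq V$ at each node, such that every edge lies in a bag and the bags containing any given vertex form a nonempty subtree. The least possible size of the largest bag is $\tw(H)+1$. By contracting any bag into a neighbouring bag that contains it, we may assume that there are at most $k$ bags, all distinct.

A \emph{partial assignment} $t$ maps a set $\supp(t)\subseteq V$ to the domain. We identify it with the set of pairs $(v,t_v)$, so $t\subseteq z$ means that $z$ extends $t$. We write $t_S$ for the restriction of $t$ to $S$. For a set $\Phi$ of maps, $\Phi|_S$ is the set of their restrictions to $S$.

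Circuits and formulas have $\wedge$ and $\vee$ gates of fan-in two. The size of a circuit counts all gates, including inputs, and the size of a formula counts its leaves. Databases always have at least one answer, so $f_D$ is not constant and constant gates can be eliminated. Random objects are in boldface and logarithms are binary. Except in Section~\ref{sec:large}, hidden constants may depend on $H$.

\section{Circuits on an arbitrary database}\label{sec:circuits}

In this section we prove Theorem~\ref{thm:main}. The upper bound is the usual dynamic program. The lower bound rests on the following notion.

\begin{definition}[Obstruction]
A family $\cS\subseteq2^V$ is an \emph{obstruction} if it is closed under subsets, contains $E$, and no tree decomposition of $H$ has all of its bags in $\cS$.
\end{definition}

Given a circuit of size $s$ for $f_D$, we show that for each obstruction $\cS$:
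\begin{itemize}
\item there is an unsolvable constraint system that is consistent on all sets in $\cS$ (Lemma~\ref{lem:labels});
\item approximating the circuit against this system trims only $O(s\log^{2k}s)$ terms, and every answer extends one of them (Lemma~\ref{lem:approx}).
\end{itemize}
The trimmed terms of all the runs then yield a cover.

\subsection{The upper bound}

\begin{lemma}[Dynamic programming]\label{lem:upper}
If $\cP$ is a cover of $D$, then $\size(f_D)=O(|\cP|)$.
\end{lemma}
\begin{proof}
Fix a rooted tree decomposition, and assign each edge to one bag containing it. For each bag $S$ and each $t\in\cP$ with support $S$, let $g_{S,t}$ be the conjunction of the following:
\begin{itemize}
\item the variables $x_{e,t_e}$ for the edges $e$ assigned to $S$, read as $0$ if $t_e\notin R_e$;
\item for each child bag $S'$, the disjunction of all $g_{S',t'}$ such that $t'$ agrees with $t$ on $S\cap S'$.
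\end{itemize}
The disjunctions depend only on $t_{S\cap S'}$ and can be shared, so $O(|\cP|)$ gates suffice. The disjunction of the gates at the root accepts exactly when the selected tuples contain an answer whose restrictions to all the bags lie in $\cP$. Now take the disjunction over the $O(1)$ tree decompositions.
\end{proof}

\subsection{Label systems}

\begin{definition}[Label system]
A \emph{label system} consists of a nonempty finite set $L_v$ for each $v\in V$ and a relation $B_e\subseteq\prod_{v\in e}L_v$ for each $e\in E$, such that no $\beta\in\prod_{v\in V}L_v$ satisfies $\beta_e\in B_e$ for all $e$.

Let $\cS\supseteq E$ be closed under subsets. The system is \emph{$\cS$-consistent} if the relations $B_e$ are part of a family of nonempty relations $B_S\subseteq\prod_{v\in S}L_v$, for $S\in\cS$, such that
\begin{equation}\label{eq:consistent}
  B_S|_{S_0}=B_{S_0}\qquad\text{whenever } S_0\subseteq S\in\cS .
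\end{equation}
\end{definition}

\begin{lemma}[Obstructions have label systems]\label{lem:labels}
For every obstruction $\cS$ there is an $\cS$-consistent label system.
\end{lemma}

The proof is postponed to Section~\ref{sec:labels}. Note that the system depends only on $H$ and $\cS$, and not on the database.

\subsection{Test inputs}\label{sec:test}

The positive test inputs are the minterms of $f_D$. For an answer $z$, let $x^z$ be the input that selects exactly the tuples $z_e$, $e\in E$.

For the negative test inputs, fix a label system and a number $L\ge2$ with $|L_v|\le L$ for all $v$. For every vertex $v$ and domain element $a$, choose $\rl(v,a)\in L_v$ uniformly and independently. For a partial assignment $t$, write $\rl(t):=(\rl(v,t_v))_{v\in\supp(t)}$. Define the input $x^{\rl}$ by
\[
  x^{\rl}_{e,t}=1\iff \rl(t)\in B_e .
\]

\begin{lemma}\label{lem:negative}
We always have $f_D(x^{\rl})=0$.
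\end{lemma}
\begin{proof}
If all the tuples of an answer $z$ were selected, then $\beta=\rl(z)$ would satisfy $\beta_e\in B_e$ for all $e$.
\end{proof}

\subsection{Labelled sunflowers}

The next lemma adapts robust sunflowers to the distribution $x^{\rl}$.

\begin{lemma}[Labelled sunflower lemma]\label{lem:pluck}
Let $S\subseteq V$ with $|S|\le w$, let $\Phi\subseteq\prod_{v\in S}L_v$, and let $\eps\in(0,1/2]$. Put
\begin{equation}\label{eq:r}
  r:=c_0L\log(w/\eps).
\end{equation}
Every family of more than $r^{|S|}$ partial assignments with support $S$ has a subfamily $\cF'$ with at least two members whose core $t_0=\bigcap\cF'$, with support $S_0$, satisfies
\[
  \Pr\big[\,\rl(t_0)\in\Phi|_{S_0}\text{ and }\rl(t)\notin\Phi\text{ for all }t\in\cF'\,\big]\le\eps .
\]
\end{lemma}
\begin{proof}
The hypothesis forces $S\neq\emptyset$. View the assignments as sets of $|S|$ pairs, and let $\cF'$ be a $(1/L,\eps)$-robust sunflower given by Theorem~\ref{thm:sunflower}.

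Condition on $\rl(t_0)=\beta_0$, where $\beta_0\in\Phi|_{S_0}$, and fix $\beta\in\Phi$ extending $\beta_0$. For $t\in\cF'$, every pair $(v,a)\in t\setminus t_0$ has $v\in S\setminus S_0$. The events $\rl(v,a)=\beta_v$ for such pairs are independent of each other and of the conditioning, and each has probability at least $1/L$. So with probability greater than $1-\eps$, some $t\in\cF'$ has all of these events occurring on $t\setminus t_0$. For that $t$ we have $\rl(t)=\beta\in\Phi$.
\end{proof}

\subsection{The approximators}

Let $\cS\supseteq E$ be closed under subsets, with all of its sets of size at most $w$, and fix an $\cS$-consistent label system. Fix $\eps\in(0,1/2]$, define $r$ by~\eqref{eq:r}, and let
\[
  K:=|\cS|\,r^w .
\]
A \emph{term} is a partial assignment $t$ with $\supp(t)\in\cS$. It \emph{accepts} $\rl$ if $\rl(t)\in B_{\supp(t)}$. A family of terms accepts $\rl$ if one of its members does.

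To \emph{pluck} a family of terms, repeat the following step for as long as possible. Choose $S\in\cS$ that is the support of more than $r^{|S|}$ terms, apply Lemma~\ref{lem:pluck} to these terms with $\Phi=B_S$, and replace $\cF'$ by its core. Every step makes the family smaller. The final family has at most $K$ terms, and each original term extends one of them. By~\eqref{eq:consistent}, for each step the probability that the core accepts $\rl$ while $\cF'$ does not is at most $\eps$.

Given a circuit, we attach a family $\cF_g$ of at most $K$ terms to each gate $g$.
\begin{itemize}
\item If $g$ is the input $x_{e,t}$, then $\cF_g=\{t\}$.
\item If $g=g'\vee g''$, then $\cF_g$ is obtained by plucking $\cF_{g'}\cup\cF_{g''}$.
\item If $g=g'\wedge g''$, form the unions $t'\cup t''$ of all $t'\in\cF_{g'}$ and $t''\in\cF_{g''}$ that agree on their common support. The unions whose support is outside $\cS$ are \emph{trimmed}. The others are plucked to obtain $\cF_g$.
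\end{itemize}

\begin{lemma}[Every answer extends a trimmed term]\label{lem:approx}
Suppose that a monotone circuit of size at most $s$ computes $f_D$, and that $2sK^2\eps<L^{-w}$. Then there is a set $\cT$ of at most $sK^2$ partial assignments, all with support outside $\cS$, such that every answer extends a member of $\cT$.
\end{lemma}
\begin{proof}
Let $\cT$ be the set of unions trimmed anywhere in the circuit. Then $|\cT|\le sK^2$.

We first consider the negative inputs. At each gate, plucking starts with at most $2K^2$ terms, and so takes at most $2K^2$ steps. Hence, except with probability $2sK^2\eps$, no step anywhere in the circuit turns a family that rejects $\rl$ into one that accepts it. When no step does so, induction on the gates shows that
\[
  \cF_g\text{ accepts }\rl\ \Longrightarrow\ g(x^{\rl})=1 .
\]
At an input this is the definition of $x^{\rl}$, and at an $\vee$-gate it is immediate. At an $\wedge$-gate, if a term $t'\cup t''$ accepts $\rl$, then so do $t'$ and $t''$, by~\eqref{eq:consistent}.

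By Lemma~\ref{lem:negative}, the family at the output gate therefore accepts with probability less than $L^{-w}$. But every term accepts with probability at least $L^{-w}$, because the relations $B_S$ are nonempty. So the family at the output gate is empty.

Now let $z$ be an answer that extends no member of $\cT$. Induction on the gates shows that whenever $g(x^z)=1$, the answer $z$ extends a term of $\cF_g$. Indeed, plucking preserves this property, and the union of two restrictions of $z$ is never trimmed. Since $f_D(x^z)=1$, the family at the output gate is nonempty, a contradiction.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, take a monotone circuit of size at most $s$ for $f_D$. We may assume that $s$ exceeds a sufficiently large constant. We will construct a cover of size $O(s\log^{2k}s)$, which proves the theorem.

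For each of the $O(1)$ obstructions $\cS$, take the label system of Lemma~\ref{lem:labels}, with $w=k$ and $\eps=s^{-2}$. Then $L=O(1)$ and $K=O(\log^ks)$, so $2sK^2\eps<L^{-k}$. Let $\cT_\cS$ be the set given by Lemma~\ref{lem:approx}.

Let $\cP$ consist of all restrictions of the members of the sets $\cT_\cS$, together with all restrictions of the tuples that label input gates. Then $|\cP|=O(s\log^{2k}s)$.

Fix an answer $z$, and let
\[
  \cS_z:=\{S\subseteq V: z_S\in\cP\}.
\]
This family is closed under subsets. It contains $E$, because $x^z$ is a minterm of $f_D$, so that each $x_{e,z_e}$ is an input of the circuit.

Suppose that $\cS_z$ is an obstruction. Then $z$ extends some $t\in\cT_{\cS_z}$, and $\supp(t)\notin\cS_z$. But $z_{\supp(t)}=t\in\cP$, which says that $\supp(t)\in\cS_z$. This contradiction shows that some tree decomposition has all of its bags in $\cS_z$. Hence $\cP$ is a cover.
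\end{proof}

\begin{remark}[Deciding is as hard as optimizing]
Replace $\vee,\wedge$ by $\min,+$ in the circuit of Lemma~\ref{lem:upper}. Since each edge is assigned to exactly one bag, the result computes the minimum weight of an answer. So a monotone Boolean circuit of size $s$ for $f_D$ yields a tropical circuit of size $O(s\log^{2k}(2s))$ for the weighted problem on the same database.
\end{remark}

\subsection{Proof of Lemma~\ref{lem:labels} (Label systems)}\label{sec:labels}

We build an infinite structure in which local consistency is evident, and then describe each of its points by a bounded amount of information.

\paragraph{Points and cells.}
Every \emph{point} has a \emph{type} in $V$. Certain finite sets of points are called \emph{cells}. The points of a cell $C$ have distinct types, and the set $\type(C)$ of these types lies in $\cS$.

Initially there are no points, and the empty set is the only cell. We proceed in stages. In each stage, for every existing cell $C$ and every $v\notin\type(C)$ with $\type(C)\cup\{v\}\in\cS$, we create a new point $u$ of type $v$. Its set of \emph{parents} is $\Pa(u):=C$, and all subsets of $C\cup\{u\}$ become cells. We order the points by time of creation, breaking ties arbitrarily. The construction has three properties.
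\begin{enumerate}
\item[(i)] Subsets of cells are cells, and $\Pa(u)\cup\{u\}$ is a cell for every point $u$.
\item[(ii)] If $C$ is a cell and $\type(C)\subseteq S\in\cS$, then $C$ extends to a cell of type $S$.
\item[(iii)] If $u$ is the latest point of a cell $C$, then $C\subseteq\Pa(u)\cup\{u\}$.
\end{enumerate}
For (ii), add one type at a time, using that $\cS$ is closed under subsets. For (iii), note that a cell which is new at some stage contains the point whose creation produced it.

\paragraph{Labels.}
At most $k^{k+1}$ points can be reached from a point $u$ by between $1$ and $k$ parent steps, and all of them precede $u$. We may therefore colour the points greedily, with finitely many colours, so that $u$ has a different colour from all of them. Define
\[
  \view_0(u):=(\type(u),\operatorname{colour}(u)),\qquad
  \view_{d+1}(u):=\big(\view_0(u),\{\view_d(p):p\in\Pa(u)\}\big).
\]
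For each $d$ there are finitely many $d$-views. By induction, $\view_{d+1}(u)$ determines $\view_d(u)$.

Let $L_v$ be the set of $2k$-views of points of type $v$. For $S\in\cS$, let $B_S$ be the set of tuples of $2k$-views of the cells of type $S$. By (i) and (ii), these relations are nonempty and satisfy~\eqref{eq:consistent}.

\paragraph{There is no solution.}
Suppose that $\beta_e\in B_e$ for all $e\in E$. For each $v$, fix a point $u_v$ of type $v$ with $\view_{2k}(u_v)=\beta_v$. Call a set $A\subseteq V$ \emph{$d$-realized} if there is a cell of type $A$ whose point of type $v$ has the same $d$-view as $u_v$, for every $v\in A$. Every edge of $H$ is $2k$-realized. So the following claim, with $U=V$ and $\cA=E$, contradicts the assumption that $\cS$ is an obstruction.

\begin{claim}
Let $U\subseteq V$ and $d=k+|U|$. If $\cA$ is a family of $d$-realized subsets of $U$, then $(U,\cA)$ has a tree decomposition with all bags in $\cS$.
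\end{claim}
\begin{proof}
We use induction on $|U|$. If $U=\emptyset$, take one empty bag.

Otherwise, fix a realizing cell for each nonempty $A\in\cA$, and call the type of its latest point the \emph{top} of $A$. Draw an arc from the top of $A$ to each other vertex of $A$. By (iii), an arc $v\to v'$ implies that
\begin{equation}\label{eq:arc}
  u_v\text{ has a parent with the same $(d-1)$-view as }u_{v'} .
\end{equation}

We show that the arcs form no directed cycle. Suppose that $v_0\to v_1\to\dots\to v_j=v_0$ with $1\le j\le k$, and note that $k<d$. Put $p_0=u_{v_0}$. If $i<j$ and $p_i$ has the same $(d-i)$-view as $u_{v_i}$, then by~\eqref{eq:arc} it has a parent $p_{i+1}$ with the same $(d-i-1)$-view as $u_{v_{i+1}}$. Thus $p_j$ is reached from $p_0$ in $j$ parent steps and has the same colour as $p_0$, which is impossible.

Hence some $v\in U$ has no incoming arc, and it is the top of every set of $\cA$ that contains it. Let $A'$ be the union of these sets, with $v$ removed. There is an arc from $v$ to each vertex of $A'$. By~\eqref{eq:arc} and (i), a subset of $\Pa(u_v)$ shows that $A'$ is $(d-1)$-realized. Adding $u_v$ to this subset gives a cell, so $A'\cup\{v\}\in\cS$.

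Apply the induction hypothesis to $U\setminus\{v\}$ and the family $\{A\in\cA:v\notin A\}\cup\{A'\}$. Attach the bag $A'\cup\{v\}$ to a bag containing $A'$. The result is the required tree decomposition.
\end{proof}

This completes the proof of Lemma~\ref{lem:labels}. \qed

\section{Entropic width and treewidth}\label{sec:widths}

We now estimate $\cov(D)$, first for the worst database of a given size and then for complete databases.

\subsection{Databases with $N$ tuples}

Theorem~\ref{thm:entw} follows from Theorem~\ref{thm:main} and the two lemmas below. The relation they express between covers and entropy is essentially known~\cite{KNS,FKZ}. We include short proofs so that the argument is self-contained.

\begin{lemma}[Some databases need large covers]
For every $\omega<\entw(H)$ and all large $N$, some database with at most $N$ tuples has $\cov(D)\ge N^{\omega}$.
\end{lemma}
\begin{proof}
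Choose $\bm Z$ for which the ratio in the definition of $\entw(H)$ is some $\omega'>\omega$. By continuity we may assume that its probabilities are rational, with common denominator $q$. Let $h:=\max_e\Ent(\bm Z_e)$, and let $m$ be the largest multiple of $q$ with $|E|2^{mh}\le N$. Then $2^{mh}=\Omega(N)$ and $m=O(\log N)$.

For $S\subseteq V$, let $T_S$ be the set of sequences of $m$ values of $\bm Z_S$ whose empirical distribution is exactly that of $\bm Z_S$. The standard estimate for type classes~\cite[Theorem~11.1.3]{CT} gives
\[
  2^{m\Ent(\bm Z_S)}/(m+1)^{\sigma}\le|T_S|\le2^{m\Ent(\bm Z_S)},
\]
where $\sigma$ is the size of the support of $\bm Z$. Regard a member of $T_S$ as a partial assignment that gives each $v\in S$ a sequence of length $m$. The database $R_e:=T_e$ has at most $N$ tuples, and every member of $T_V$ is an answer.

Let $\bm z$ be uniform in $T_V$. By symmetry under permutations of the $m$ positions, $\bm z_S$ is uniform in $T_S$. Every tree decomposition has a bag $S$ with $\Ent(\bm Z_S)\ge\omega'h$. So for any cover $\cP$, the answer $\bm z$ always extends a member of $\cP$ whose support is such a set $S$. It extends any one such member with probability at most $(m+1)^\sigma2^{-m\omega'h}$. Therefore $|\cP|\ge N^{\omega'-o(1)}$.
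\end{proof}

\begin{lemma}[All databases have small covers]
Every database with at most $N$ tuples, where $N\ge2$, satisfies $\cov(D)\le N^{\entw(H)}(2\log N)^{O(1)}$.
\end{lemma}
\begin{proof}
There are at most $N^k$ answers. Let $X$ be a nonempty set of answers. For $z\in X$ and $S\subseteq V$, let $j_S(z)$ be the integer part of $\log|\{z'\in X:z'_S=z_S\}|$. The vector $(j_S(z))_S$ takes at most $M:=(k\log N+1)^{2^k}$ values. So it equals a fixed vector $(j_S)_S$ on some $X'\subseteq X$ with $|X'|\ge|X|/M$.

Let $\bm Z$ be uniform on $X'$. Then $\bm Z_S$ takes at most $|X|/2^{j_S}$ values, each with probability at most $2^{j_S+1}/|X'|$. Hence it takes at most $2M\cdot2^{\Ent(\bm Z_S)}$ values.

Since $\Ent(\bm Z_e)\le\log N$ for every edge, some tree decomposition has $\Ent(\bm Z_S)\le\entw(H)\log N$ for all of its bags. (This is trivial if $|X'|=1$.) Thus $2kMN^{\entw(H)}$ partial assignments cover the answers in $X'$. Start with all the answers, remove $X'$, and repeat. No answer remains after $O(M\log N)$ rounds.
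\end{proof}

\subsection{Complete databases}

\begin{proof}[Proof of Theorem~\ref{thm:sub}(a)]
All $n^k$ maps $V\to[n]$ are answers. In any cover, each answer extends a partial assignment whose support has at least $\tw(H)+1$ vertices. Such an assignment has at most $n^{k-\tw(H)-1}$ extensions. So $\cov(D)\ge n^{\tw(H)+1}$, and Theorem~\ref{thm:main} applies.
\end{proof}

The same bound determines the exponent of the uncoloured homomorphism problem. Recall that the \emph{core} of a graph $H$ is a smallest subgraph $H'$ to which $H$ has a homomorphism. Every homomorphism from $H'$ to itself is an automorphism. The following is a monotone counterpart, with exact exponents, of a theorem of Grohe~\cite{Grohe}.

\begin{corollary}
Let $H$ be a fixed graph with at least one edge, and let $H'$ be its core. Deciding whether $H$ has a homomorphism to a given $n$-vertex graph has monotone circuit complexity $n^{\tw(H')+1-o(1)}$.
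\end{corollary}
\begin{proof}
The problem is the same for $H$ and for $H'$. It is obtained from $\SUB_{H',n}$ by identifying some variables and setting others to $0$, which gives the upper bound.

For the lower bound, split the host into equal parts indexed by the vertices of $H'$, and allow edges only between parts that are adjacent in $H'$. A homomorphism from $H'$ to such a host, followed by the projection to $H'$, is an automorphism. Composing with the inverse of this automorphism gives a correctly coloured copy of $H'$. So the restricted function is $\SUB_{H',\lfloor n/|V(H')|\rfloor}$.
\end{proof}

\subsection{Large patterns}\label{sec:large}

For fixed $H$, the Erd\H os--Rado sunflower lemma could replace Theorem~\ref{thm:sunflower}. The robust bound matters when $H$ grows, because it makes the parameter $r$ in~\eqref{eq:r} linear in $L$. We combine it with small parity labels, in the style of Tseitin formulas and of~\cite{ABD}.

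\begin{theorem}\label{thm:large}
There is an absolute constant $c$ with the following property. Let $H$ be a graph with $k$ vertices, none of them isolated, with maximum degree $\Delta$ and treewidth $w\ge2$. For all $n\ge2$,
\[
  \size(\SUB_{H,n})\ge\frac{n^{w+1}}{(c\,2^{\Delta}k^2\log n)^{2w}} .
\]
\end{theorem}
\begin{proof}
Let $\cS$ consist of the sets of at most $w$ vertices. By the theorem of Seymour and Thomas~\cite{ST}, we can choose a component $C(S)$ of $H-S$ for each $S\in\cS$, so that $C(S)\subseteq C(S_0)$ whenever $S_0\subseteq S$.

Fix $u_0\in C(\emptyset)$. Let $L_v$ be the set of $\mathbb F_2$-vectors, indexed by the edges at $v$, whose sum is $1$ if $v=u_0$ and $0$ otherwise. Call $y\in\mathbb F_2^E$ \emph{$u$-defective} if $u$ is the only vertex $v$ at which the restriction of $y$ is not in $L_v$. For $u\in C(\emptyset)$, the indicator of a path from $u_0$ to $u$ is $u$-defective. Let $B_S$ consist of the labellings of $S$ induced by vectors that are $u$-defective for some $u\in C(S)$.

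Let $S_0\subseteq S$. Adding a path inside $C(S_0)$ moves a defect from any vertex of $C(S_0)$ into $C(S)$, and does not change the labels on $S_0$. This proves~\eqref{eq:consistent}. A solution of all the constraints $B_e$ would define a vector $y$ with no defect, and summing over all vertices would give $0=1$. We thus have an $\cS$-consistent label system with $L=2^\Delta$.

Take $\eps=n^{-2w-3}$. Then $r=O(2^\Delta k\log n)$ and $K\le(2kr)^w$. Suppose that a circuit has size $s<n^{w+1}/(2kr)^{2w}$. Then $sK^2<n^{w+1}$ and $L^w\le r^w\le n^{w+1}$, so $2sK^2\eps<L^{-w}$. By Lemma~\ref{lem:approx}, every map $V\to[n]$ extends one of $sK^2$ partial assignments, each defined on at least $w+1$ vertices. This requires $sK^2\ge n^{w+1}$, a contradiction.
\end{proof}

\section{Monotone formulas}\label{sec:formulas}

For formulas, tree decompositions are replaced by elimination forests. A \emph{root path} in a rooted forest is the set consisting of a vertex and its ancestors. An \emph{elimination forest} of $H$ is a rooted forest on $V$ in which every edge of $H$ is contained in a root path. The tree-depth $\td(H)$ is the least possible size of the largest root path.

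A \emph{forest cover} of $D$ is a set $\cP$ of partial assignments such that, for every answer $z$, some elimination forest has $z_S\in\cP$ for all of its root paths $S$. Let $\fcov(D)$ be the least size of a forest cover.

\begin{theorem}\label{thm:formula}
Fix $H$. The function $f_D$ has a monotone formula of size $O(\fcov(D))$. If it has a monotone formula of size at most $s$, where $s\ge2$, then $\fcov(D)\le s\cdot2^{O(\sqrt{\log s})}$.
\end{theorem}

The counting in the proof of Theorem~\ref{thm:sub}(a) gives $\fcov(D)\ge n^{\td(H)}$ for the complete database. So Theorem~\ref{thm:sub}(b) follows from Theorem~\ref{thm:formula}.

For the upper bound, use the program of Lemma~\ref{lem:upper} with the empty set and the root paths as bags. A partial assignment on a root path has a unique restriction to the parent bag. Hence no gate is used twice, and the program is a formula. The rest of the section proves the lower bound.

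\subsection{Balancing}

We need a size--depth trade-off in the style of Bshouty, Cleve and Eberly~\cite{BCE} and Bonet and Buss~\cite{BB}. We recall the argument, to make clear that it preserves monotonicity.

\begin{lemma}[Balancing]\label{lem:balance}
A monotone formula of size at most $s$, where $s\ge2$, is equivalent to one of size at most $s\cdot2^{\sqrt{\log s}}$ and depth $2^{O(\sqrt{\log s})}$.
\end{lemma}
\begin{proof}
Let $q=2^{\lceil\sqrt{\log s}\rceil}$ and $\theta=1/\log q$, so that $q^\theta=2$. We recursively transform a formula $F$ of size $m$ into one of size at most $m^{1+\theta}$.

If $m\ge2$, there is a subformula $G=G_1\circ G_2$ of size greater than $(1-1/q)m$ whose parts have sizes $m_1,m_2\le(1-1/q)m$. Let $F_b$ be obtained from $F$ by replacing $G$ with the constant $b$. It has at most $m_0:=m-m_1-m_2<m/q$ variable leaves. By monotonicity,
\[
  F=F_0\vee\big(F_1\wedge(G_1\circ G_2)\big).
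\]
Eliminate constants and recurse on the four pieces. The resulting size is at most $2m_0^{1+\theta}+m_1^{1+\theta}+m_2^{1+\theta}\le m^{1+\theta}$, since $2m_0^\theta\le m^\theta$. Each level of recursion adds at most $3$ to the depth and multiplies sizes by at most $1-1/q$. So the depth is $O(q\log s)$.
\end{proof}

\subsection{Label systems}

A \emph{forest obstruction} is a family $\cS\supseteq E$, closed under subsets, such that no elimination forest has all of its root paths in $\cS$. Fix one.

A sequence $\sigma$ of distinct vertices is \emph{admissible} if its set of entries lies in $\cS$. Let $L_v$ be the set of admissible sequences that end in $v$. For a set $S$ of entries of an admissible $\sigma$, let $\sigma[S]$ give each $v\in S$ the prefix of $\sigma$ that ends in $v$. Let $B_e$ be the set of all labellings of the form $\sigma[e]$.

\begin{lemma}
The sets $L_v$ and the relations $B_e$ form a label system.
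\end{lemma}
\begin{proof}
Suppose that $\beta_e\in B_e$ for all $e$. Declare $v'$ to be an ancestor of $v$ if $\beta_{v'}$ is a proper prefix of $\beta_v$. This defines a rooted forest on $V$. The labels on any edge are prefixes of one sequence, so it is an elimination forest. The root path of $v$ consists of entries of $\beta_v$, and hence lies in $\cS$. This contradicts the choice of $\cS$.
\end{proof}

\subsection{The approximators}

Take a formula of size at most $s$ for $f_D$, where $s$ exceeds a sufficiently large constant, and balance it using Lemma~\ref{lem:balance}. It now has at most $2s\cdot2^{\sqrt{\log s}}\le2s^2$ gates. We use the test inputs of Section~\ref{sec:test}, with $w=k$, $\eps=s^{-3}$ and $r$ as in~\eqref{eq:r}.

In this section, a \emph{term} is a pair $(t,\Phi)$ with $\Phi\subseteq\prod_{v\in\supp(t)}L_v$. It accepts $\rl$ if $\rl(t)\in\Phi$. Suppose that $t'$ and $t''$ agree on their common support. The \emph{join} of $(t',\Phi')$ and $(t'',\Phi'')$ is then $(t'\cup t'',\Phi)$, where $\Phi$ consists of the labellings whose restrictions lie in $\Phi'$ and in $\Phi''$. It accepts exactly when both terms do.

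Each gate $g$ receives an initial family $\cI_g$ and a final family $\cF_g$.
\begin{itemize}
\item If $g$ is the input $x_{e,t}$, then $\cI_g=\{(t,B_e)\}$.
\item If $g=g'\vee g''$, then $\cI_g=\cF_{g'}\cup\cF_{g''}$.
\item If $g=g'\wedge g''$, then $\cI_g$ consists of all joins of a term in $\cF_{g'}$ with a term in $\cF_{g''}$.
\end{itemize}
We obtain $\cF_g$ from $\cI_g$ by plucking. As long as more than $r^{|S|}$ terms share a support $S$ and a relation $\Phi$, we replace the subfamily given by Lemma~\ref{lem:pluck} with the single term $(t_0,\Phi|_{S_0})$. Nothing is trimmed.

There are $O(1)$ pairs $(S,\Phi)$. So $|\cF_g|\le K$ and $|\cI_g|\le2K^2$, for some $K=O(\log^ks)$. Moreover, every $(t,\Phi)\in\cI_g$ has a \emph{projection} in $\cF_g$, that is, a term $(t_{S_0},\Phi|_{S_0})$ with $S_0\subseteq\supp(t)$.

\begin{lemma}[The output rejects]\label{lem:output}
Every term $(t,\Phi)$ in the final family of the output gate has $\Phi=\emptyset$.
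\end{lemma}
\begin{proof}
There are at most $4s^2K^2$ plucking steps. As in Lemma~\ref{lem:approx}, except with probability $4s^2K^2\eps$, every gate $g$ such that $\cF_g$ accepts $\rl$ satisfies $g(x^{\rl})=1$. By Lemma~\ref{lem:negative}, the final family of the output accepts with probability at most $4K^2/s<L^{-k}$. A term with $\Phi\ne\emptyset$ accepts with probability at least $L^{-k}$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Carry out the construction above for each of the $O(1)$ forest obstructions. In each run, consider every path from the output to a leaf, and every choice of at most $k$ terms from the initial families on that path. If their partial assignments are compatible, put all restrictions of their union into $\cP$. Also put into $\cP$ all restrictions of the tuples that label leaves. If $d$ is the depth of the balanced formula, then
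\[
  |\cP|\le O\big(s\cdot2^{\sqrt{\log s}}\cdot(1+2K^2(d+1))^k\big)=s\cdot2^{O(\sqrt{\log s})}.
\]

Fix an answer $z$, and let $\cS:=\{S:z_S\in\cP\}$. As before, $\cS$ is closed under subsets and contains $E$. It remains to show that $\cS$ is not a forest obstruction. Suppose that it is, and consider the run for $\cS$.

Call the output gate \emph{active}. Make both children of an active $\wedge$-gate active. At an active $\vee$-gate, choose one child that accepts $x^z$ and make it active. All active gates accept $x^z$.

Going up from the leaves, we choose for each active gate $g$ a term $i_g\in\cI_g$ and a projection $j_g\in\cF_g$ of it. At a leaf, $i_g$ is the only term of $\cI_g$. At an $\vee$-gate, $i_g=j_{g'}$ for the active child $g'$. At an $\wedge$-gate, $i_g$ is the join of $j_{g'}$ and $j_{g''}$. The partial assignments of all these terms are restrictions of $z$, so the joins exist.

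Going down from the output, we define a sequence $\sigma_g$ for each active gate. Take the sequence of its parent, or the empty sequence at the output, and append the vertices in the support of $i_g$ that are not yet present. This is well defined because the formula is a tree. The set of entries of $\sigma_g$ is a union of supports of initial terms along one path, and at most $k$ of these supports suffice to form it. By the definition of $\cP$, this set lies in $\cS$. So $\sigma_g$ is admissible.

Say that a term $(t,\Phi)$ \emph{holds at $g$} if $\supp(t)$ consists of entries of $\sigma_g$ and $\sigma_g[\supp(t)]\in\Phi$. We claim that $i_g$ and $j_g$ hold at $g$, and argue by induction from the leaves.

At a leaf, $i_g$ holds by the definition of $B_e$. Now let $g'$ be an active child of $g$, so that $j_{g'}$ holds at $g'$. The support of $j_{g'}$ is contained in that of $i_g$, and hence consists of entries of $\sigma_g$. Since $\sigma_g$ is a prefix of $\sigma_{g'}$, the two sequences give this support the same labels. Thus $j_{g'}$ holds at $g$. It follows that $i_g$ holds at $g$, whether it is one such term or the join of two. In all cases, the projection $j_g$ of $i_g$ then holds at $g$ as well.

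At the output, we obtain a term of the final family with a nonempty relation. This contradicts Lemma~\ref{lem:output}. Hence $\cP$ is a forest cover.
\end{proof}

\section{Further directions}

All of our lower bounds are for monotone computation. The conjectures of~\cite{Marx10,KR} for unrestricted algorithms and formulas remain open, as does the exponent $\Omega(\tw)$ for bounded-depth circuits.

Entropy is submodular, so entropic width is at most submodular width. By Theorem~\ref{thm:entw}, submodular width is the monotone exponent of a query exactly when the two widths coincide. We do not know whether they always do. A query that separates them would be one whose monotone complexity depends on non-Shannon information inequalities.

It would also be interesting to remove the dependence on the maximum degree from Theorem~\ref{thm:large}, and to reduce the loss in Theorem~\ref{thm:formula} to a polylogarithmic factor. The superpolylogarithmic part of that loss comes only from balancing.

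\end{document}
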